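# Nonexistence of decaying solutions to the gravity water wave equations in finite depth

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the two-dimensional gravity water wave equations over a flat bottom. We show that a nontrivial, exponentially localized disturbance with nonnegative excess volume never returns to rest: the solution either breaks down in finite time or fails to decay. The data may have any size. If the solution is global and eventually stays below an absolute threshold, then along a sequence of times tending to infinity a fixed amount of energy is found beyond a line of supercritical speed. Thus the small data decay theorems known in deep water and in three dimensions fail for every such datum.

**Keywords:** Water waves; finite depth; solitary waves; test functions; Liouville theorem

**2020 MSC:** 76B15, 76B25, 35B40, 35Q53

## 1. Introduction

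A heap of water released in a shallow channel sends out a wave that does not disperse. This has been known experimentally since the work of Russell, and we study it here for the full Euler equations. With gravity and undisturbed depth equal to one, the fluid occupies $\Omega=\Omega_t=\{(x,y):-1<y<\eta(t,x)\}$, and
$$
\begin{cases}
u_t+u\cdot\nabla u+\nabla p=-(0,1),\quad \operatorname{div}u=\operatorname{curl}u=0&\text{in }\Omega,\\
u_2=0&\text{on }y=-1,\\
p=0,\quad \eta_t+u_1\eta_x=u_2&\text{on }\Gamma=\{y=\eta\}.
\end{cases}\tag{1.1}
$$
We call a solution *regular* if $\inf_x(1+\eta)>0$ and $\eta,u,p+y$ are smooth in time with values in $H^\infty$. For the local theory see [19]. The energy density is
$$
e=\frac12\eta^2+\frac12\int_{-1}^{\eta}|u|^2dy .
$$
The excess volume, the momentum and the energy,
$$
\mathcal M=\int\eta\,dx,\qquad \mathcal P=\int_\Omega u_1,\qquad E_0=\int e\,dx,
$$
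are conserved. Linear waves travel with speed at most $1$.

In deep water, small localized data give global solutions that decay. This was proved by Germain, Masmoudi and Shatah [12] and Wu [30] in three dimensions, and by Ionescu and Pusateri [16] and Alazard and Delort [2] in two. Wang [29] treated three dimensions over a flat bottom.

The two-dimensional problem in finite depth is different, because it has arbitrarily small solitary waves [5, 11]. Pego and Sun [24] proved that these are linearly asymptotically stable. Harrop-Griffiths, Ifrim and Tataru [14] obtained a lifespan of order $\varepsilon^{-2}$ for data of size $\varepsilon$, and pointed out that solitary waves should be essential on longer time scales. Morawetz and virial estimates were proved in [3, 4].

Which data fail to decay is understood for the Korteweg–de Vries (KdV) model. A nontrivial localized datum with nonnegative integral has a bound state [28], and so produces a soliton [10]. See [15] for the time at which this happens. Hammack and Segur [13] compared the predictions of this model with experiments. However, the KdV approximation of (1.1) is justified only for small long waves and for a limited time [8, 26]. The system (1.1) has no known inverse scattering theory, and its energy–momentum functional is strongly indefinite (see [24]). We know of no earlier result that excludes decay for an open set of data for (1.1).

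The aim of this paper is to prove that the volume criterion for non-decay holds for (1.1) itself. The proof is by contradiction. Suppose that no energy travels at a supercritical speed. For $c>1$ close to $1$, we slide a line of slope $c$ from the right until it touches the wave. Nothing useful is known about the solution behind this line. We control that region with exponential test functions, which decay there and see a positive quadratic term. The same test functions show that the line touches the wave at a very late time.

After rescaling we obtain a KdV solution that stays behind a line for all positive and negative times, and we prove that it is a soliton. Finally we show that the waves behind a leading solitary wave can only push it forward. Such a wave cannot approach the line and then fall back, which gives the contradiction.

Put
$$
N(t)=\|\eta(t)\|_{C^7(\mathbb R)}+\|u(t)\|_{C^7(\Omega_t)} .
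$$
We assume throughout that, for some $\mu_0>0$,
$$
0<\int e^{\mu_0|x|}\,e(0,x)\,dx<\infty .\tag{1.2}
$$
Our main results are the following.

**Theorem 1.1.** *There is an absolute constant $\delta>0$ with the following property. Let $(\eta,u)$ be a regular solution on $[0,\infty)$ satisfying (1.2) and $\mathcal M+\mathcal P\ge0$. If $\limsup_{t\to\infty}N(t)<\delta$, then for some $c_*>1$*
$$
\limsup_{t\to\infty}\int_{x>c_*t}e(t,x)\,dx>0 .
$$

**Theorem 1.2.** *Let $(\eta,u)$ be a maximal regular solution satisfying (1.2) and $\mathcal M\ge-|\mathcal P|$. Then either its lifespan is finite, or*
$$
\limsup_{t\to\infty}N(t)>0 .
$$
*If the solution is global and $\eta,u$ are bounded in $C^8$ uniformly in time, then*
$$
\limsup_{t\to\infty}\|\eta(t)\|_{L^\infty}>0 .
$$

**Remark 1.1.** Theorem 1.2 covers every nontrivial localized datum with $\int\eta(0,x)dx\ge0$, however large or small. This includes a hump released from rest, and every localized disturbance of still water that preserves its volume.

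**Remark 1.2.** We do not prove global existence. Nor do we prove that the supercritical part of the solution converges to a solitary wave.

Several ingredients come from earlier work. The use of a positive quadratic flux near a wave front is due to Sideris [27]. Exponential test functions were used for semilinear waves by Yordanov and Zhang [31], and Lai and Zhou [18] used their decay to handle a region where only crude bounds are available. We also use the relative energy method [9], Kato's smoothing estimate [17], and the compactness and rigidity scheme of Martel and Merle [21]. The Miura–Gardner transform [23] was applied to KdV solitons in [7, 22]. The Liouville theorem below assumes neither closeness to a soliton nor decay on the left.

The paper is organized as follows. Section 2 introduces the test functions and the solitary waves. Section 3 contains the weighted energy estimates, and Section 4 the bound behind the front. In Section 5 we identify the shape of the front, and in Section 6 we estimate its motion. The two theorems are proved in Sections 7 and 8.

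## 2. Preliminaries

In Sections 2–7 we fix a solution as in Theorem 1.1. Constants are absolute unless a dependence is indicated. The symbol $o(1)$ refers to the limit in which the small parameter, $\lambda$ or $\mu$, tends to zero with this solution fixed. An integral in $y$ without limits runs from $-1$ to $\eta$. We set
$$
\kappa=\frac87,\qquad Q(X)=\frac12\operatorname{sech}^2\frac X2,\qquad c_\zeta=\Big(\frac{\tan\zeta}{\zeta}\Big)^{1/2}.
$$

**Lemma 2.1.** *For some $\mu_1>0$, the functions $\eta,u,p+y$ and their derivatives are $O(e^{-\mu_1|x|})$, locally uniformly in $t$.*

*Proof.* Both $N(t)$ and $(1+\eta)^{-1}$ are bounded uniformly in time, and in this proof constants may depend on these bounds. The function $\Pi=p+y$ satisfies $\Delta\Pi=-\operatorname{div}(u\cdot\nabla u)$, with $\Pi=\eta$ on $\Gamma$ and $\Pi_y=0$ on the bottom.

Let $g\ge0$ be the bounded solution of $-\Delta g=1$ with $g=0$ on $\Gamma$ and $g_y=0$ on the bottom. Then $g$ and $\nabla g$ are uniformly bounded. If $W(x)>0$ is bounded and $|W'|+|W''|\lesssim\mu W$, Green's formula for $Wg$ and $\Pi^2$ gives
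$$
\int_\Omega W(\Pi^2+g|\nabla\Pi|^2)\lesssim\int W\eta^2+\mu\int_\Omega W\Pi^2+\int_\Omega W|u|(|\Pi|+g|\nabla\Pi|).
$$
Thus $\int_\Omega W\Pi^2\lesssim\int We$ for small $\mu$. Since $e_t+\partial_x\int u_1(\Pi+\frac12|u|^2)dy=0$, Gronwall's inequality bounds $\int We$ on bounded time intervals. Let $W$ increase to $\cosh\mu x$ and interpolate with the $H^\infty$ bounds. ∎

After a translation in time we may therefore assume that $N(t)\le\delta$ for all $t\ge0$.

The next identity is of the kind found in [1, 6].

**Lemma 2.2.** *For small complex $\zeta\ne0$ let $h=e^{\zeta x}\cos\zeta(y+1)$ and*
$$
F_\zeta=c_\zeta\int\!\!\int_0^\eta h\,dy\,dx+\frac1\zeta\int_\Omega u\cdot\nabla h .
$$
*Then $F_\zeta'=\zeta c_\zeta F_\zeta+\zeta R_\zeta$, where*
$$
R_\zeta=\int_\Omega e^{\zeta x}\big[(u_1^2-u_2^2)\cos\zeta(y+1)-2u_1u_2\sin\zeta(y+1)\big]+\int e^{\zeta x}\frac{1-\cos\zeta\eta}{\zeta^2\cos\zeta}\,dx .
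$$

*Proof.* Write $F_\zeta=c_\zeta I_1+I_2$. The kinematic condition gives $I_1'=\zeta I_2$. The momentum equation gives
$$
\zeta I_2'=\int_\Omega u\cdot(\nabla^2h)u-\int\eta\,(h_y-\eta_xh_x)|_\Gamma\,dx .
$$
Differentiating $\int_0^\eta yh_x\,dy$ in $x$ shows that the last integral equals $\int(h(x,\eta)-h(x,0))dx$. The addition formula for the cosine now gives $I_2'=I_1\tan\zeta+\zeta R_\zeta$. Since $\tan\zeta=\zeta c_\zeta^2$, the lemma follows. ∎

From now on $\lambda>0$ is small and
$$
c=c_\lambda=1+\lambda^2/6+O(\lambda^4).
$$
We need the classical solitary waves together with a uniform expansion of their tails. We obtain it by the fixed point method of [5, 11, 24].

**Lemma 2.3.** *There is a traveling wave $(\bar\eta,\bar u,\bar p)$ of speed $c$ with*
$$
\bar u_1-i\bar u_2=\tfrac23\lambda^2Q_\lambda\big(\lambda(x-ct+i(y+1))\big),\qquad \bar p=c\bar u_1-\tfrac12|\bar u|^2-y .
$$
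*Here $Q_\lambda$ is holomorphic in $|\operatorname{Im}X|<\frac12$ and real on $\mathbb R$. In this strip $Q_\lambda\to Q$ uniformly, and*
$$
|Q_\lambda(X)|\lesssim e^{-|\operatorname{Re}X|},\qquad |Q_\lambda(X)-\alpha_\lambda e^X|\lesssim e^{\kappa\operatorname{Re}X},\qquad\alpha_\lambda\to2 .\tag{2.1}
$$

*Proof.* Let $D=-i\partial$. We seek a conformal map $Z(\zeta)=\zeta+\int_0^\zeta f$ of $\{0<\operatorname{Im}\zeta<1\}$ onto the fluid domain, with $f=(\operatorname{sech}D)G$ and $G$ real and even. The surface elevation is then $h=D^{-1}(\tanh D)G$, and we set $(\bar u_1-i\bar u_2)\circ Z=cf/(1+f)$. The remaining condition is Bernoulli's law,
$$
(c^2-2h)\big((1+G)^2+h'^2\big)=c^2.
$$
With $G(s)=\frac23\lambda^2P(\lambda s)$ and $T_\lambda=\tanh(\lambda D)/(\lambda D)$, it becomes $P=M_\lambda\mathcal N_\lambda(P)$, where $M_\lambda=\lambda^2(c^2-T_\lambda)^{-1}$ and
$$
\mathcal N_\lambda(P)=\tfrac23\Big[2PT_\lambda P-\big(\tfrac12c^2-\tfrac23\lambda^2T_\lambda P\big)\big(P^2+(i\tanh(\lambda D)P)^2\big)\Big].
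$$
In $|\operatorname{Im}k|\le2$ the symbol of $M_\lambda$ has the form
$$
M_\lambda(k)=\frac{3+o(1)}{1+k^2}+O(\lambda^2),\tag{2.2}
$$
with a constant numerator and a holomorphic remainder. For small $|\lambda k|$ this follows by expanding $\tanh s/s$ as a function of $s^2$ at $s^2=-\lambda^2$. Elsewhere the denominator is bounded below.

Let $\mathcal X_a$ be the space of even functions, real on $\mathbb R$ and holomorphic in $|\operatorname{Im}X|<1$, with finite norm $\sup_{|s|<1}\|\cosh(aX)P(X+is)\|_{H^1(\mathbb R)}$. On $\mathcal X_{3/4}$, the maps $P\mapsto P-M_\lambda\mathcal N_\lambda(P)$ are uniformly $C^2$ near $Q$. Their values at $Q$ tend to zero, because $Q-Q''=3Q^2$.

Their derivatives at $Q$ tend in norm to $I-6(1-\partial^2)^{-1}Q$. Indeed, $T_\lambda-1$ and $\tanh\lambda D$ are $O(\lambda)$ with a loss of one derivative, and $(1-\partial^2)^{-1}$ recovers this loss. The limit is a compact perturbation of the identity. It is injective, since the decaying solutions of $P-P''=6QP$ are multiples of the odd function $Q'$. The contraction principle therefore gives solutions $P\to Q$.

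Now $\mathcal N_\lambda(P)$ is bounded in $\mathcal X_{3/2}$, and $\operatorname{sech}(\lambda k)M_\lambda(k)$ also has the form (2.2). For $n\in\mathcal X_{3/2}$ and $\operatorname{Re}X\le0$,
$$
(1-\partial^2)^{-1}n=\tfrac12e^X\int e^{-s}n(s)ds+O(e^{3\operatorname{Re}X/2}).
$$
This proves (2.1) for $\operatorname{sech}(\lambda D)P$. The map $X\mapsto\lambda Z(X/\lambda)$ is $O(\lambda^2)$-close to the identity, and on the left it is a translation up to $O(\lambda^2e^{\operatorname{Re}X})$. Composing with its inverse proves the lemma. ∎

We use the variables
$$
X=\lambda(x-ct-x_0),\qquad\tau=\tfrac16\lambda^3(t-t_0),
$$
where $x_0,t_0$ will be chosen later. A *reference flow* $(\bar\eta,\bar u,\bar p)$ is either the rest state $(0,0,-y)$, or the solitary wave centered at $X=\gamma$, with $\gamma$ in a fixed compact interval. For the rest state put $b=\bar Q=0$. For the solitary wave put
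$$
b=\lambda^2e^{-|X-\gamma|},\qquad\bar Q=Q_\lambda(X-\gamma).
$$
A reference flow solves the Euler equations in the whole strip $|y|\le1$. Cauchy's estimates and the relation $c\bar\eta=\int_{-1}^{\bar\eta}\bar u_1dy$ give, in this strip,
$$
\begin{gathered}
|\nabla^j\bar u|+|\partial_x^j\bar\eta|\le C_j\lambda^jb,\\
|\partial_x^j(\bar\eta-\tfrac23\lambda^2\bar Q)|+|\partial_x^j(\bar u_1-\tfrac23\lambda^2\bar Q)|+|\partial_x^j\bar u_2|\le C_j\lambda^{j+1}b .
\end{gathered}\tag{2.3}
$$

Finally we quote the linear stability theorem of Pego and Weinstein. We use it with $a=\kappa/2=4/7$.

**Lemma 2.4** ([25]). *Let $0<a<1/\sqrt3$ and $\dot Q=Q+\frac12XQ'$. The equation*
$$
w_\tau-w_X+w_{XXX}+6(Qw)_X=0\tag{2.4}
$$
*generates a strongly continuous semigroup on $L^2(e^{2aX}dX)$. There is $b_0>0$ such that, in this space,*
$$
w(\tau)=a_0Q'+a_1(\dot Q-\tau Q')+O\big(e^{-b_0\tau}\|w(0)\|\big)\qquad(\tau\ge0),
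$$
*where $|a_0|\lesssim\|w(0)\|$ and $a_1=2\int Qw(0)dX$.*

## 3. Weighted Estimates For The Relative Energy

Given a reference flow, put $\xi=\eta-\bar\eta$, $v=u-\bar u$, $\pi=p-\bar p$ and
$$
e=\frac12\int|v|^2dy-\int_{\bar\eta}^\eta\bar p\,dy,\qquad R=\frac12\xi^2+\int(v_1^2-v_2^2)dy .
$$
For the rest state, $e$ is the energy density and $R$ is a form of the radiation stress [20]. In general, the second term of $e$ is $\frac12\xi^2(1+O(b))$, and $\pi|_\Gamma=\xi(1+O(b))$.

We have $(\partial_t+u\cdot\nabla)v=-\nabla\pi-v\cdot\nabla\bar u$. Multiply by $v$, integrate in $y$, and use
$$
\bar p\,(\bar u_2-\eta_x\bar u_1)|_\Gamma=\int_{\bar\eta}^\eta\bar u\cdot\nabla\bar p\,dy-\partial_x\int_{\bar\eta}^\eta\bar p\bar u_1dy .
$$
This gives
$$
e_t+J_x=-r,\tag{3.1}
$$
where
$$
\begin{aligned}
J&=\int\big(\pi v_1+\tfrac12u_1|v|^2\big)dy-\int_{\bar\eta}^\eta\bar p\bar u_1dy,\\
r&=\int v\cdot(v\cdot\nabla\bar u)dy+\int_{\bar\eta}^\eta(\bar p_t+\bar u\cdot\nabla\bar p)dy .
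\end{aligned}
$$
The last integrand vanishes at $y=\bar\eta$, and its $y$-derivative is $\partial_x\bar u_1+O(\lambda^2b)$. Hence (2.3) yields
$$
r=\tfrac23\lambda^3\bar Q_X\,R+O(\lambda^2be).\tag{3.2}
$$

We introduce
$$
g=\tfrac12\big((1+\eta)^2-(1+y)^2\big),\qquad\theta=\frac{\int g\pi\,dy}{\int g\,dy},
$$
$$
d=(\xi-\theta)^2+\theta_x^2+\int\big((v_1-\theta)^2+v_2^2\big)dy,
$$
$$
A=|\xi|+|\xi_x|+|\xi_{xx}|+\sup_y(|v|+|\nabla v|).
$$
The quantity $d$ measures the distance from a long wave of height $\theta$ moving to the right. For small $\delta$,
$$
e\lesssim\theta^2+d,\qquad\theta^2\le\tfrac{11}{10}e+Cd .\tag{3.3}
$$

**Lemma 3.1.** *Let $W=e^{\mu x}$ with $0\le\mu\le\kappa\lambda$, and let $E=\int We\,dx$. If $\delta$ and $\lambda$ are small, then*
$$
\int W\theta^2+\Big|\int WJ\Big|\lesssim E,\qquad\int W(e-J)\ge\frac12E-C\int W\xi^2,\tag{3.4}
$$
$$
\int W(e-J)\ge c_0\int Wd-\frac{\mu^2}9\int W\theta^2-C\int W(A+b)\theta^2,\tag{3.5}
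$$
$$
\int WR\ge\frac12\int W\xi^2-C\delta E .\tag{3.6}
$$

*Proof.* Put $B=A+b\lesssim\delta$. If $f_y=0$ on the bottom, Green's formula gives
$$
\int W(1+\eta)(1+\eta_x^2)f^2|_\Gamma\,dx-\int_\Omega Wf^2=2\int_\Omega Wg(|\nabla f|^2+f\Delta f)-\int_\Omega f^2(Wg)_{xx},\tag{3.7}
$$
and $(Wg)_{xx}=W(\mu^2g+O(B))$. Moreover $\Delta\pi=-\operatorname{div}(v\cdot\nabla(v+2\bar u))$, and the vector field here is tangent to the bottom. Therefore
$$
\Big|\int_\Omega Wgf\Delta\pi\Big|\lesssim\int_\Omega WB|v|(|f|+g|\nabla f|).\tag{3.8}
$$
Taking $f=\pi$ gives $\int_\Omega W\pi^2\lesssim\int W\xi^2+\delta^2E$. Since $J=\int\pi v_1dy+O(Be)$, we obtain (3.4).

Hardy's inequality gives $\int(\pi-\theta)^2dy\lesssim\int g\pi_y^2dy$. Differentiating $\int g(\pi-\theta)dy=0$ in $x$, and using $\int g\,dy=\frac13(1+\eta)^3$, we get
$$
\theta_x^2\le(3+C\delta)\int g|\nabla\pi|^2dy .\tag{3.9}
$$
Let $d_0=\int(g|\nabla\pi|^2+\frac12(v_1-\pi)^2+\frac12v_2^2)dy$. Then $d\lesssim d_0+(\xi-\theta)^2$. Apply (3.7) and (3.8) to $f=\pi-\theta$. The term containing $\theta_{xx}$ vanishes, because $\int gf\,dy=0$. We find $\int W(\xi-\theta)^2\lesssim\int W(d_0+B^2e)$, and so by (3.3)
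$$
\int Wd\lesssim\int W(d_0+B^2\theta^2).\tag{3.10}
$$

Next,
$$
e-J=\tfrac12\int\big((v_1-\pi)^2+v_2^2\big)dy+\tfrac12\Big(\xi^2-\int\pi^2dy\Big)+O(Be).
$$
Using (3.7) with $f=\pi$, together with (3.8) and (3.10), we get
$$
\int W(e-J)=\int Wd_0-\frac{\mu^2}6\int W\theta^2+O\Big(\int W(B\theta^2+\delta d_0)\Big).
$$
By (3.9) and the inequality $\int W\theta_x^2\ge\frac14\mu^2\int W\theta^2$,
$$
\frac34\int Wd_0\ge\Big(\frac1{16}-C\delta\Big)\mu^2\int W\theta^2.
$$
Since $\frac16-\frac1{16}<\frac19$, this proves (3.5).

For (3.6), put $z=x+i(y+1)$ and $f=e^{\mu z}(v_1-iv_2)^2$, which is holomorphic. Let $\Psi$ be holomorphic and real on the bottom, with $\Psi'=1-(\bar u_1-i\bar u_2)/c$. Then $\operatorname{Im}\Psi=1$ on $y=\bar\eta$. The theorems of Stokes and Cauchy give
$$
\int_\Omega f\,\overline{\Psi'}=\int_\Gamma f\operatorname{Im}\Psi\,dz=\int Wv_1(x,-1)^2dx+O\Big(\int W|\xi|\,|v|^2|_\Gamma\,dx\Big).
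$$
The real part of the left side is $\int_\Omega W(v_1^2-v_2^2)+O(\delta E)$. Also
$$
|v|^4|_\Gamma\lesssim\int(|v|^4+|v|^3|v_y|)dy\lesssim\delta^2e .\tag{3.11}
$$
This proves (3.6). ∎

We now rescale. Let $\langle v_1\rangle$ be the depth average of $v_1$, and set
$$
\hat e=\lambda^{-4}e,\qquad\hat d=\lambda^{-6}d,\qquad U=\frac{3\theta}{2\lambda^2},\qquad V=\frac{3(\xi+\langle v_1\rangle)}{4\lambda^2}.
$$
Then
$$
V^2\lesssim\hat e\lesssim U^2+\lambda^2\hat d,\qquad U_X^2+\lambda^{-2}(U-V)^2\lesssim\hat d .\tag{3.12}
$$
For $0<\nu\le\kappa$ put
$$
\mathcal E_\nu=\int e^{\nu X}\hat e\,dX,\qquad\mathcal D_\nu=\int e^{\nu X}\hat d\,dX,\qquad\mathcal L_\nu=\lambda^{-2}\int e^{\nu X}b\,\hat e\,dX .
$$
A prime on a rescaled function of time denotes $d/d\tau$.

**Lemma 3.2.** *For an absolute constant $c_1>0$,*
$$
\mathcal E_\nu'+c_1\nu(\mathcal E_\nu+\mathcal D_\nu)\le C\nu\lambda^{-2}\int e^{\nu X}AU^2dX+C\mathcal L_\nu,\tag{3.13}
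$$
$$
\mathcal E_\nu'+c_1\nu(\mathcal E_\nu+\mathcal D_\nu)\le C\nu\,\mathcal E_\nu^{2/3}\mathcal E_{\nu/3}+C\mathcal L_\nu .\tag{3.14}
$$

*Proof.* With $W=e^{\nu X}$, identity (3.1) gives
$$
\frac d{dt}\int We=-\nu\lambda\Big((c-1)\int We+\int W(e-J)\Big)-\int Wr .\tag{3.15}
$$
Since $\frac{11}{10}\cdot\frac{\kappa^2}9<\frac16$, inequality (3.13) follows from (3.2), (3.3) and (3.5).

Apply the Gagliardo–Nirenberg inequality between $L^2$ and $C^7$ over the interval $(x-1,x+1)$, first to $(\xi,v)$ and then to $(\xi-\theta(x),\,v-(\theta(x),0))$. Since $A\lesssim\delta$, this gives
$$
A(x)\lesssim\Big(\delta\int_{x-1}^{x+1}e\Big)^{1/3},\qquad A(x)\lesssim|\theta(x)|+\Big(\delta\int_{x-1}^{x+1}d\Big)^{1/3}.\tag{3.16}
$$
Hence $\lambda^{-2}\int e^{\nu X}AU^2\lesssim\int e^{\nu X}|U|^3+\delta\mathcal D_\nu$. By (3.4), $\int e^{\nu X}U^2\lesssim\mathcal E_\nu$. Integrating $(U^2)_X$ from $+\infty$ shows that $e^{\nu X}U^2\lesssim(\mathcal E_\nu\mathcal D_\nu)^{1/2}$. Therefore
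$$
\int e^{\nu X}|U|^3\lesssim(\mathcal E_\nu\mathcal D_\nu)^{1/4}\mathcal E_{\nu/2}\le\mathcal D_\nu^{1/4}\mathcal E_\nu^{1/2}\mathcal E_{\nu/3}^{3/4}.
$$
Young's inequality gives (3.14), after decreasing $c_1$. ∎

The next lemma is an approximate weak form of KdV.

**Lemma 3.3.** *Let $\omega\in C_c^\infty(\mathbb R)$, and put*
$$
H(X)=\int e^{(4/7+is)X}\omega(s)ds,\qquad H^\sharp=\frac{e^{4X/7}}{1+X^2}.
$$
*There is a $C^1$ function $G(\tau)$ such that*
$$
G=\int HV\,dX+O_\omega\Big(\int H^\sharp(\lambda\hat e^{1/2}+\lambda^2\hat e)dX\Big),
$$
$$
G'=\int(H'''-H')V\,dX+\int H'\big(6\bar QU+\tfrac92\lambda^{-4}R\big)dX+O_\omega\Big(\lambda\int H^\sharp(\hat e^{1/2}+\hat e+\hat d^{1/2})dX\Big).
$$

*Proof.* Let $\sigma=\frac47+is$ and $\zeta=\lambda\sigma$. Lemma 2.2 also holds for the reference flow. By (2.3),
$$
F_\zeta-\bar F_\zeta=\int e^{\zeta x}\big(\xi+\langle v_1\rangle+O(\lambda e^{1/2}+e)\big)dx,
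$$
$$
R_\zeta-\bar R_\zeta=\int e^{\zeta x}\big(R+\tfrac23\lambda^2\bar Q(\xi+2\langle v_1\rangle)+O(\lambda e+\lambda be^{1/2})\big)dx,
$$
where a bar on $F_\zeta$ or $R_\zeta$ refers to the reference flow. Moreover
$$
\xi+2\langle v_1\rangle=3\theta+O(d^{1/2}),\qquad 6\lambda^{-3}\zeta(c_\zeta-c)=\sigma^3-\sigma+O(\lambda^2).
$$
Take
$$
G=\frac3{4\lambda}\int e^{-\zeta(ct+x_0)}(F_\zeta-\bar F_\zeta)\,\omega(s)ds .
$$
On the support of $\omega$, the $s$-derivatives of the error densities obey the same bounds as the densities themselves. Two integrations by parts in $s$ produce the factor $(1+X^2)^{-1}$. ∎

## 4. Upper Bound For The Energy Behind The Front

In this section the reference flow is the rest state. Put $E_\mu=\int e^{\mu x}e\,dx$. The sign condition is used only in the following lemma.

**Lemma 4.1.** *There are absolute constants $\epsilon,c_2>0$ such that, if $\delta$ is small, the function $\Theta_\mu=e^{-\mu c_\mu t}(F_\mu-\epsilon E_\mu)$ satisfies*
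$$
\frac{d\Theta_\mu}{dt}\ge\frac{\epsilon\mu}4e^{-\mu c_\mu t}E_\mu,\qquad\Theta_\mu(1/\mu)\ge c_2E_0
$$
*for all sufficiently small $\mu>0$.*

*Proof.* Let $W=e^{\mu x}$, and let $\|\cdot\|$ be the norm of $L^2(Wdx)$. We have $R_\mu=\int WR+O(\mu E_\mu)$ and $dE_\mu/dt=\mu\int WJ$. Choose $\epsilon$ small and then $\delta\ll\epsilon$. Lemma 2.2, (3.4) and (3.6) give
$$
\frac{d\Theta_\mu}{dt}\ge\frac\mu4e^{-\mu c_\mu t}\big(\|\eta\|^2+\epsilon E_\mu\big).\tag{4.1}
$$
Also $\Theta_\mu(0)=\mathcal M+\mathcal P-\epsilon E_0+o(1)$. Define $\iota\ge0$ by
$$
\iota^2E_0=\mu\int_0^{1/\mu}\|\eta\|^2dt.
$$
It suffices to bound $\iota$ below by an absolute constant independent of $\epsilon$.

By (3.4), $E_\mu\sim E_0$ on $[0,1/\mu]$, so $\iota\lesssim1$. Let $\phi$ be the velocity potential that vanishes at $x=+\infty$, and let $\Phi=\phi|_\Gamma$. Bernoulli's law and (3.11) give $\Phi_t=-\eta+O(\delta e^{1/2})$. Since $\Phi(0)$ is bounded and decays exponentially on the right, $\mu\|\Phi(0)\|=o(1)$. Hence, on $[0,1/\mu]$,
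$$
\mu\|\Phi\|+\mu\Big(\int_\Omega W\phi^2\Big)^{1/2}\lesssim(\iota+\delta+o(1))E_0^{1/2}.
$$
Since $\int W\eta_t\Phi=\int_\Omega W(|u|^2+\mu\phi u_1)$, we have the virial identity (compare [4, 6])
$$
2E_\mu=\frac d{dt}\int W\eta\Phi-\mu\int_\Omega W\phi u_1+2\|\eta\|^2+O(\delta E_\mu).
$$
Averaging over $[0,1/\mu]$ gives $1\lesssim\iota+\delta+o(1)$, as required. ∎

From now until the end of Section 6 we assume that
$$
\lim_{t\to\infty}\int e^{\kappa\lambda(x-c_\lambda t)}\,e(t,x)\,dx=0\quad\text{for all small }\lambda>0 .\tag{H}
$$
In Section 7 we show that this is impossible. Put $Y=\mathcal E_\kappa$. Under (H) this function attains its maximum over $t\ge0$, and we choose $x_0=x_0(\lambda)$ so that
$$
\max_{t\ge0}Y=1 .\tag{4.2}
$$

**Lemma 4.2.** *Fix $0<\nu\le\kappa$. Then $\mathcal E_\nu|_{t=0}=o(1)$. For sufficiently small $\lambda$ and all $t\ge0$,*
$$
\mathcal E_\nu\le C\nu^{-3},\qquad\int_\tau^{\tau+1}\mathcal D_\nu\le C_\nu .\tag{4.3}
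$$

*Proof.* First let $\nu\le\frac12$. Put $\mu=\nu\lambda$ and $\mathcal F=\lambda^{-1}e^{-\mu(ct+x_0)}(F_\mu-\epsilon E_\mu)$. Splitting the integral at $X=0$ and using (4.2), we get
$$
|\mathcal F|\lesssim\int e^{\nu X}\hat e^{1/2}dX\lesssim(\mathcal E_\nu/\nu)^{1/2}+1 .
$$
Lemma 4.1 gives $\mathcal F'\ge\frac32\epsilon\nu\mathcal E_\nu-C\nu|\mathcal F|$. Consequently
$$
\mathcal F'\ge c_3(\nu\mathcal E_\nu+\nu^2\mathcal F^2)-C .\tag{4.4}
$$
Since $\mathcal F$ does not blow up in finite time, we must have $\mathcal F\le C/\nu$.

Evaluate this bound at $t=1/\mu$. Lemma 4.1 gives $e^{-\nu\lambda x_0}\lesssim\lambda/(\nu E_0)$. As $\nu$ is arbitrary, $e^{-\lambda x_0}$ tends to zero faster than every power of $\lambda$. Therefore $\mathcal F$ and every $\mathcal E_\nu$, $0<\nu\le\kappa$, are $o(1)$ at $t=0$.

Now (4.4) also gives $\mathcal F\ge-C/\nu$, and then
$$
\int_\tau^{\tau+1}\mathcal E_\nu\lesssim\nu^{-2}.
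$$
By (3.14), $(\mathcal E_\nu^{1/3})'\le C\nu\mathcal E_{\nu/3}$. Integrate this from a time in the preceding unit interval at which $\mathcal E_\nu\lesssim\nu^{-2}$, or else from $t=0$. We obtain $\mathcal E_\nu\lesssim\nu^{-3}$. The range $\frac12<\nu\le\kappa$ follows by Hölder's inequality and (4.2). The bound for $\mathcal D_\nu$ follows by integrating (3.14). ∎

## 5. The Shape Of The Front

Consider the KdV equation in a moving frame,
$$
w_\tau-w_X+w_{XXX}+3(w^2)_X=0,\qquad(\tau,X)\in\mathbb R^2 .\tag{5.1}
$$
We call a distributional solution *admissible* if it is weakly continuous in $\tau$ with values in $L^2(e^{\kappa X}dX)$ and, for every $0<\nu\le\kappa$,
$$
\sup_\tau\Big(\int e^{\nu X}w^2dX+\int_\tau^{\tau+1}\!\!\int e^{\nu X}w_X^2\,dX\,d\tau'\Big)<\infty .
$$

**Lemma 5.1** (Liouville theorem). *Let $w$ be admissible, with $\int e^{\nu X}w^2dX\le C\nu^{-3}$ for all $\tau$ and $0<\nu\le\kappa$. Then $w=0$, or $w=Q(X-\gamma)$ for a constant $\gamma$.*

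*Proof.* For admissible $w$ and $k\ge\frac12$, let $\psi$ be the Jost solution
$$
\psi_{XX}=(k^2-w)\psi,\qquad\psi=(1+o(1))e^{-kX+k(4k^2-1)\tau}\quad(X\to+\infty).
$$
Its Volterra equation shows that these asymptotics are uniform in $\tau$. It also shows that $\psi$ and $\psi_X$ depend continuously on $k$ and on $w(\tau)$ in the weak topology, locally uniformly in $X$. We claim that
$$
\psi_\tau=w_X\psi-(2w+4k^2-1)\psi_X .\tag{5.2}
$$
For a smooth potential $w$, the difference $n$ of the two sides satisfies $n=o(e^{-kX})$ and
$$
n_{XX}-(k^2-w)n=-(w_\tau-w_X+w_{XXX}+6ww_X)\psi .
$$
Apply this to a mollification of $w$ in $(\tau,X)$. The bracket is then the $X$-derivative of a function that tends to zero in $L^2_{\rm loc}(\mathbb R;L^2(e^XdX))$. Solving for $n$ from $+\infty$ and integrating by parts shows that $n\to0$ in $L^2_{\rm loc}$. This proves (5.2).

*Step 1. The Jost solutions are positive.* Let $k>\frac12$, and suppose that $\psi$ has a zero at some time, say $\tau=0$. Let $Z(\tau)$ be the largest zero of $\psi(\tau,\cdot)$, or $-\infty$ if there is none. Zeros are simple, so $Z$ is continuous with values in $[-\infty,\infty)$. Near each point, the function $\psi_*=\psi\mathbf 1_{X>Z}$ coincides with $0$ or with $\max(\psi,0)$. By (5.2), $(\psi^2)_\tau+j_X=0$, where
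$$
j=-4\psi_X^2+(8k^2-1-2w)\psi^2=(\psi^2)_{XX}-6\psi_X^2+(6k^2-1)\psi^2 .
$$
At a zero of $\psi$ we have $j\le0$. Hence, if $\chi\ge0$ is smooth, bounded with its derivatives, nondecreasing in $X$ and zero far to the left, then
$$
\frac d{d\tau}\int\chi\psi_*^2\le\int\big(\chi_\tau+\chi_{XXX}+(6k^2-1)\chi_X\big)\psi_*^2 .\tag{5.3}
$$

The hypothesis with $\nu=1/r$ gives $\int_{-r}^\infty|w|\lesssim r^2$ for large $r$. Gronwall's inequality for $\sqrt r|\psi|+|\psi_X|$ then gives $|\psi|\le e^{Cr^{3/2}}$ on $X\ge-r$, uniformly on bounded time intervals. In (5.3) take
$$
\chi=\chi_0(X)\,\ell\big(\Lambda(X+r)-(\Lambda^3+6k^2\Lambda)\tau\big),\qquad\ell(s)=\frac1{1+e^{-s}},\qquad\Lambda=K_0\sqrt r .
$$
Here $\chi_0$ increases from $0$ to $1$ on $[-2r-1,-2r]$, and $K_0$ is a large constant.

Since $\ell'''\le\ell'$, the integrand on the right of (5.3) is nonpositive for $X\ge-2r$. The remaining part is at most $C\Lambda^3e^{-(K_0-C)r^{3/2}}$, which tends to zero as $r\to\infty$. Moreover $\chi\to1$ for $0\le\tau\le1/(2K_0^2)$. Fatou's lemma and iteration in time give
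$$
\int\psi_*^2(\tau)\,dX\le\int\psi_*^2(0)\,dX<\infty\qquad(\tau\ge0).
$$
On the other hand, the uniform asymptotics at $+\infty$ bound the left side below by a positive multiple of $e^{2k(4k^2-1)\tau}$. This is a contradiction.

Thus $\psi>0$ for $k>\frac12$. In the limit $k=\frac12$ we get $\psi\ge0$, and hence $\psi>0$ because zeros are simple.

*Step 2. A monotone quantity.* Let $w$ be any admissible solution whose Jost solution at $k=\frac12$ is positive. Put $\rho=\frac12+\psi_X/\psi$. By the equation for $\psi$ and (5.2),
$$
w=-\rho_X+\rho-\rho^2,\qquad\rho_\tau=(-\rho_{XX}+\rho-3\rho^2+2\rho^3)_X .\tag{5.4}
$$
Testing the first equation with the square of a cut-off function bounds $\rho^2$, and then $\rho_X$, locally in $L^1$. Hence
$$
|\rho(X)|\lesssim1+\int_{X-2}^{X+2}|w|.
$$
For large $X$ the Volterra equation gives $|\rho(X)|\lesssim\int_X^\infty e^{X-s}|w(s)|ds$. So $\rho$ grows more slowly than any exponential on the left, and $\int e^{\nu X}\rho^2$ is bounded in $\tau$ for each $0<\nu\le\kappa$.

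The function
$$
\tilde w=\rho_X+\rho-\rho^2=-w+2\rho-2\rho^2
$$
is therefore admissible. That it solves (5.1) follows by applying $\partial_X+1-2\rho$ to the second equation in (5.4). This is legitimate because $\rho$ is locally in $L^\infty_\tau H^1\cap L^2_\tau H^2$. Integration by parts gives
$$
\frac d{d\tau}\int e^X\rho^2=-\int e^X(3\rho_X^2-4\rho^3+3\rho^4)=-3\int e^X\tilde w^2 .\tag{5.5}
$$

*Step 3. Conclusion.* The quantity differentiated in (5.5) is bounded on $\mathbb R$. Hence $\int e^X\tilde w^2(\tau_i)\to0$ along some sequence $\tau_i\to-\infty$.

The Jost solution of $\tilde w$ at $k=\frac12$ is $\psi^{-1}\int_X^\infty\psi^2$, which is positive. So Step 2 applies to $\tilde w$ and yields a function $\tilde\rho$. Since $\tilde w(\tau_i)\rightharpoonup0$, we have $\tilde\rho(\tau_i)\to0$ locally uniformly. The bounds with $\nu=\frac12$ and $\nu=\kappa$ then give $\int e^X\tilde\rho^2(\tau_i)\to0$. This integral is nonincreasing in $\tau$, so $\tilde\rho=0$ and $\tilde w=0$.

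It follows that $\rho_X=-\rho(1-\rho)$. At each time, either $\rho=0$, or $\rho=(1+e^{X-\gamma})^{-1}$ and $w=Q(X-\gamma)$. By (5.5), $\int e^X\rho^2$ is constant. Thus the same case, with the same $\gamma$, occurs at all times. ∎

A superscript $\gamma$ will indicate that the reference flow is the solitary wave centered at $\gamma$, and $Y^\gamma=\mathcal E^\gamma_\kappa$. Let
$$
\alpha=\frac49\int e^{\kappa X}Q^2dX,\qquad K=\{\gamma:\tfrac14\le\alpha e^{\kappa\gamma}\le2\}.
$$
By (2.3) and (4.3), for each fixed $\nu\in(0,\kappa]$ and small $\lambda$,
$$
\mathcal E_\nu^\gamma\le C_\nu\qquad(\gamma\in K).\tag{5.6}
$$

**Lemma 5.2.** *Let $\lambda\to0$ along a sequence, and let $t_0=t_0(\lambda)\ge0$ be times at which $Y\ge\frac12$. Then $\lambda^3t_0\to\infty$. Along a subsequence there is $\gamma$ in the interior of $K$ such that*
$$
Y^\gamma\to0,\qquad Y\to\alpha e^{\kappa\gamma},
$$
*locally uniformly in $\tau\in\mathbb R$.*

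*Proof.* Use the rest state as reference, and extend the rescaled quantities by zero to $t<0$. By (4.3), each function $G$ of Lemma 3.3 is bounded, and its derivative is bounded in $L^2_{\rm loc}$ apart from a jump of size $o(1)$ at $t=0$. Also $G-\int HV\to0$ uniformly.

The functions $H$ are dense in $L^2(e^{-\kappa X}dX)$. Thus, along a subsequence, $V(\tau)\rightharpoonup w(\tau)$ in $L^2(e^{\kappa X}dX)$ for every $\tau$, with $w$ weakly continuous. In particular, the mollifications of $V$ in $X$ converge strongly in $L^2_{\rm loc}(\mathbb R^2)$. By (3.12) and (4.3) it follows that
$$
U\to w\quad\text{in }L^2_{\rm loc}\big(\mathbb R;L^2(e^{\nu X}dX)\big),\qquad0<\nu<\kappa .\tag{5.7}
$$
The tails in $X$ are controlled here by (4.3) with a smaller and a larger exponent. Furthermore
$$
\tfrac92\lambda^{-4}R=3U^2+O\big(\lambda^2\hat d+\lambda|U|\hat d^{1/2}+|\eta|U^2\big),
$$
and $\eta$ is bounded and tends to zero locally in measure in $(\tau,X)$. Lemma 3.3 therefore shows that $w$ solves (5.1). By (4.3), $w$ satisfies the hypotheses of Lemma 5.1.

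Suppose that $w=0$. Then $\mathcal E_{\kappa/3}\to0$ in $L^1_{\rm loc}$, by (3.12) and (5.7). Since $Y\le1$ and $Y|_{t=0}=o(1)$, inequality (3.14) gives $Y|_{\tau=0}\to0$, which is false. Hence $w=Q(X-\gamma)$ for all $\tau$. This forces $\lambda^3t_0\to\infty$.

By (2.3) and (5.7), $\mathcal E^\gamma_{\kappa/3}\to0$ in $L^1_{\rm loc}$. Since $2\kappa/3\le1$, we have $\mathcal L_\kappa^\gamma\le C_\gamma\mathcal E^\gamma_{\kappa/3}$. As $Y^\gamma$ is bounded, integrating (3.14) from far in the past gives $Y^\gamma\to0$ locally uniformly. The triangle inequality then gives $Y\to\alpha e^{\kappa\gamma}$. This limit lies in $[\frac12,1]$, so $\gamma$ is interior to $K$. ∎

## 6. Estimates For The Motion Of The Leading Wave

For $\gamma,\gamma'\in K$, Lemma 2.3 and (2.3) give
$$
\mathcal E_\nu^{\gamma'}\lesssim\mathcal E_\nu^\gamma+|\gamma-\gamma'|^2,\qquad|\gamma-\gamma'|^2\lesssim Y^\gamma+Y^{\gamma'} .\tag{6.1}
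$$
Hölder's inequality and (5.6) give
$$
\mathcal E^\gamma_1\lesssim(Y^\gamma)^{3/4},\qquad\mathcal E^\gamma_{\kappa/3}\lesssim(\mathcal E^\gamma_1)^{3/8},\qquad\mathcal E^\gamma_{4/7}\lesssim(\mathcal E^\gamma_1)^{9/16}.\tag{6.2}
$$

Let $\bar E_0$ be the energy of the solitary wave. By the formula for $\bar p$,
$$
\mathcal I:=E_0-\bar E_0-\int e\,dx=\int_\Omega v\cdot\bar u+c\int\!\!\int_{\bar\eta}^\eta\bar u_1\,dy\,dx,
$$
where $e$ and $v$ are taken relative to the wave centered at $\gamma$. We measure the excess speed of the leading wave by
$$
\beta(\tau,\gamma)=\tfrac94\lambda^{-3}\mathcal I-\epsilon_1\lambda^2\mathcal E_1^\gamma .
$$

**Lemma 6.1.** *The absolute constant $\epsilon_1>0$ can be chosen so that, for small $\delta$ and $\lambda$ and all $\gamma\in K$,*
$$
\beta=2\int\bar QV\,dX+O\big(\lambda(Y^\gamma)^{1/2}\big),\qquad|\beta|+|\partial_\gamma\beta|\lesssim(Y^\gamma)^{1/2},\tag{6.3}
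$$
$$
\partial_\tau\beta\ge\epsilon_1\mathcal E_1^\gamma-CY^\gamma .\tag{6.4}
$$

*Proof.* The formula for $\beta$ and the bound for $|\beta|$ follow from (2.3) and (6.2). The integral of $\bar p_x$ over the domain of the solitary wave is zero. Hence
$$
\partial_\gamma\mathcal I=-\lambda^{-1}\Big(\int_\Omega v\cdot\bar u_x+\int\!\!\int_{\bar\eta}^\eta\bar p_x\,dy\,dx\Big).
$$
Also $|\partial_\gamma e|\lesssim be^{1/2}$. These two facts give the bound for $\partial_\gamma\beta$.

Put $\Xi=\lambda^{-3}\int e^X\xi^2dx$. By (3.1), $d\mathcal I/dt=\int r\,dx$. By (2.1), $\bar Q_X=\alpha_\lambda e^{X-\gamma}+O(e^{\kappa X})$. Thus (3.2) and (3.6) give
$$
\tfrac94\lambda^{-3}\partial_\tau\mathcal I\ge c_4\Xi-C\delta\mathcal E_1^\gamma-CY^\gamma .
$$
By (3.15) and (3.4), $\lambda^2\partial_\tau\mathcal E_1^\gamma\le-2\mathcal E_1^\gamma+C\Xi$. Choose $\epsilon_1$ small and then $\delta\ll\epsilon_1$. ∎

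This is the last restriction on $\delta$.

Now let $t_0$ be a time at which $Y=1$. Fix a large number $L$ and put $\tau_j=jL$. Let $j_-\le j\le j_+$ be the largest range of consecutive integers containing $0$ on which $t\ge0$ and $Y(\tau_j)\ge\frac12$. This range is finite by (H). For these $j$, choose $\gamma_j\in K$ to minimize $Y^\gamma(\tau_j)$, and set
$$
n_j=Y^{\gamma_j}(\tau_j)^{1/2},\qquad\beta_j=\beta(\tau_j,\gamma_j),\qquad D_j=\int_{\tau_j}^{\tau_{j+1}}\mathcal E_1^{\gamma_j}d\tau .
$$
Apply Lemma 5.2 to arbitrary sequences of these times, and use (6.1)–(6.3). Uniformly in $j$, we get
$$
n_j+|\beta_j|+D_j=o(1),\qquad Y(\tau)=\alpha e^{\kappa\gamma_j}+o(1)\quad\text{for }|\tau-\tau_j|\le L .\tag{6.5}
$$
The same lemma shows that $\tau_{j_--1}$ corresponds to a positive time. Hence $Y(\tau_{j_\pm})=\frac12+o(1)$ by the maximality of the range, and
$$
\gamma_0-\gamma_{j_\pm}=\kappa^{-1}\log2+o(1).\tag{6.6}
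$$
So the leading wave first advances and then falls back.

**Lemma 6.2.** *There is an absolute constant $C_0$ with the following property. For every large $L$ there is $C_1$ such that, for small $\lambda$ and $j_-\le j<j_+$,*
$$
n_{j+1}\le\tfrac12n_j+C_0|\beta_j|+C_1D_j^{9/16},\tag{6.7}
$$
$$
|\gamma_{j+1}-\gamma_j-L\beta_j|\le C_0n_j+C_1D_j^{9/16},\tag{6.8}
$$
$$
\beta_{j+1}-\beta_j\ge\tfrac12\epsilon_1D_j-C_1n_j^2 .\tag{6.9}
$$

*Proof.* Use the reference flow centered at $\gamma_j$, and translate $\tau_j$ to $0$. By (3.14), (6.2) and Gronwall's inequality for $(Y^{\gamma_j})^{1/3}$,
$$
\sup_{[0,L]}Y^{\gamma_j}+\int_0^L\mathcal D_\kappa^{\gamma_j}d\tau\le C_L(n_j^2+D_j^{9/8}).\tag{6.10}
$$
By (6.1), the same bound holds for $n_{j+1}^2$ and for $|\gamma_{j+1}-\gamma_j|^2$. By (6.1) and (6.3), it holds for $|\beta(L,\gamma_{j+1})-\beta(L,\gamma_j)|$. Integrating (6.4) and using $D_j=o(1)$, we get (6.9).

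Suppose that no $C_1$ makes (6.7) and (6.8) true. By the preceding bounds, there is then a sequence $\lambda\to0$, with indices $j$, along which one of them fails and
$$
n:=n_j>0,\qquad D_j^{9/16}=o(n).
$$
We may assume that $\gamma_j$ converges. We write $Q$ for the soliton centered at its limit.

By (6.2), $\int_0^L\mathcal E^{\gamma_j}_{4/7}=o(n)$. So the quadratic terms in the formula for $G'$ in Lemma 3.3 are $o(n)$ in $L^1(0,L)$. Since $\lambda^2\hat e\lesssim\hat e^{1/2}$, splitting at $X=-r$ gives
$$
\lambda^2\int H^\sharp\hat e\,dX\le C_r\lambda^2Y^{\gamma_j}+Cr^{-1}(Y^{\gamma_j})^{1/2}.
$$
Hence $G-\int HV=o(n)$ uniformly on $[0,L]$.

In view of (6.10), the compactness argument of Lemma 5.2 applies to $V/n$ and $U/n$. Along a subsequence, $V(\tau)/n\rightharpoonup w(\tau)$ in $L^2(e^{\kappa X}dX)$ for every $\tau\in[0,L]$, and $U/n\to w$ in $L^2([0,L]\times[-r,r])$ for every $r$. The limit solves (2.4), and $\|w(0)\|\lesssim1$. The test functions $H$ form a core for the adjoint generator, so $w$ is the semigroup solution. Let $a_0,a_1$ be its coefficients in Lemma 2.4. Then $|a_0|+|a_1|\lesssim1$, and $\beta_j/n\to a_1$ by (6.3).

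Now move the reference wave to
$$
\gamma'=\gamma_j+n(La_1-a_0).
$$
The normalized difference between the solution and this wave converges locally to
$$
w+(La_1-a_0)Q'=a_1\big(\dot Q+(L-\tau)Q'\big)+O(e^{-b_0\tau}).
$$
The extra factor $e^{-|X-\gamma'|}$ in $\mathcal L^{\gamma'}_\kappa$ makes the tails in $X$ negligible. Hence (2.3), (3.12) and (6.10) give
$$
\limsup n^{-2}\int_0^Le^{-c_1\kappa(L-\tau)}\mathcal L_\kappa^{\gamma'}d\tau\lesssim a_1^2+e^{-c_5L}.
$$
By (6.1) and (6.2), $Y^{\gamma'}(0)\lesssim L^2n^2$ and
$$
\int_0^L(Y^{\gamma'})^{2/3}\mathcal E_{\kappa/3}^{\gamma'}d\tau\le C_Ln^{4/3}(D_j^{3/8}+n^2)=o(n^2).
$$
Inequality (3.14) now yields, for large $L$,
$$
\limsup n^{-1}Y^{\gamma'}(L)^{1/2}\le C|a_1|+\tfrac14 ,
$$
with $C$ independent of $L$. Finally, $n_{j+1}\le Y^{\gamma'}(L)^{1/2}$ and $|\gamma_{j+1}-\gamma'|\lesssim Y^{\gamma'}(L)^{1/2}$. Thus both (6.7) and (6.8) eventually hold along the sequence, provided that $C_0$ is a large enough absolute constant. This is a contradiction. ∎

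## 7. Proof For Theorem 1.1

We first show that (H) is false. Assume (H), and fix $L\ge4C_0^2+3$ large enough for Lemma 6.2. Write $\Delta f_j=f_{j+1}-f_j$ and
$$
q_j=\beta_j-4C_1n_j^2 .
$$
Squaring (6.7) gives $n_{j+1}^2\le\frac12n_j^2+C(\beta_j^2+D_j^{9/8})$. Together with (6.9) and (6.5), this gives
$$
\Delta q_j\ge\tfrac14\epsilon_1D_j-Cq_j^2 .\tag{7.1}
$$
In particular, $q_j>0$ implies $q_{j+1}>0$, and
$$
D_j^{9/16}\lesssim(\Delta q_j)_+^{9/16}+|q_j|^{9/8}.
$$
Combining (6.7) with (6.8), and using $|q_j-\beta_j|=o(n_j)$, we obtain
$$
\Delta\gamma_j-4C_0\Delta n_j\ge2q_j-C(\Delta q_j)_+^{9/16}\qquad\text{if }q_j>0,\tag{7.2}
$$
$$
\Delta\gamma_j+4C_0\Delta n_j\le-2|q_j|+C(\Delta q_j)_+^{9/16}\qquad\text{if }q_j\le0 .\tag{7.3}
$$
We shall use Young's inequality in the form
$$
Cs^{9/16}\le q+C'sq^{-7/9}\qquad(s\ge0,\ q>0).\tag{7.4}
$$

*Case $q_0>0$.* Then $q_j>0$ for $0\le j\le j_+$, and
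$$
C(\Delta q_j)_+^{9/16}\le q_j+C_2\big(\Delta(q^{2/9})_j\big)_+ .
$$
For $0<\Delta q_j\le q_j$ this follows from (7.4). For $\Delta q_j>q_j$ it holds because $\Delta(q^{2/9})_j\gtrsim(\Delta q_j)^{2/9}$. By (7.1), the negative part of $\Delta(q^{2/9})_j$ is $O(q_j^{11/9})$. So (7.2) shows that
$$
\gamma_j-4C_0n_j+C_2q_j^{2/9}
$$
is nondecreasing for $0\le j\le j_+$. Hence $\gamma_0\le\gamma_{j_+}+o(1)$.

*Case $q_0\le0$.* Then $q_j\le0$ for $j_-\le j\le0$. If $j<0$ and $\Delta q_j>0$, concavity gives
$$
-\Delta(|q|^{2/9})_j\ge\tfrac29|q_j|^{-7/9}\Delta q_j.
$$
By (7.1), the positive part of $\Delta(|q|^{2/9})_j$ is $O(|q_j|^{11/9})$. So (7.3) and (7.4) show that, for large $C_2$,
$$
\gamma_j+4C_0n_j+C_2|q_j|^{2/9}
$$
is nonincreasing for $j_-\le j\le0$. Hence $\gamma_0\le\gamma_{j_-}+o(1)$.

Both cases contradict (6.6). Therefore (H) is false.

Suppose now that $\int_{x>c't}e\,dx\to0$ for every $c'>1$. Fix a small $\lambda$ and $1<c'<c_\lambda$. Use the rest state as reference, with $x_0=0$. By (3.16), $\sup_{x\ge c't}A\to0$ as $t\to\infty$. By (3.4) with $\mu=0$, $\int\theta^2dx\lesssim E_0$. Splitting the integral in (3.13) at $x=c't$ gives, for large $t$,
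$$
Y'\le-\tfrac12c_1\kappa Y+C_\lambda E_0\,e^{-\kappa\lambda(c_\lambda-c')t}.
$$
Thus $Y\to0$, which is (H). This contradiction proves Theorem 1.1. ∎

## 8. Proof For Theorem 1.2

The reflection $x\mapsto-x$ preserves $\mathcal M$ and changes the sign of $\mathcal P$. So we may assume that $\mathcal M+\mathcal P\ge0$. Suppose that the solution is global and $N(t)\to0$. Then the hypotheses of Theorem 1.1 hold. With the rest state as reference, $A\to0$ uniformly, so (3.13) implies (H). This is impossible by Section 7, which proves the first assertion.

For the second, suppose that the $C^8$ norms are bounded and $\|\eta(t)\|_{L^\infty}\to0$. By interpolation, $\eta\to0$ in $C^7$. Elliptic estimates bound $\nabla p$, and hence $u_t$ and $\eta_{tt}$, uniformly for large $t$. Interpolation in time gives $\|\eta_t\|_{L^\infty}\to0$.

The flux $q=\int u_1dy$ is bounded in $L^2$ and satisfies $q_x=-\eta_t$. Therefore $\|q\|_{L^\infty}\to0$. The stream function is bounded and harmonic, equal to $0$ on the bottom and to $q$ on $\Gamma$. By the maximum principle it tends to zero uniformly. Interpolation gives $u\to0$ in $C^7$. Hence $N(t)\to0$, which contradicts the first assertion. ∎
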